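\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theo]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Sc}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\Sp}{\operatorname{Sp}}

\title[Gases of nearly circular hard particles]{Failure of the Ergodic Hypothesis for Gases of Nearly Circular Hard Particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
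This article concerns $N\ge 2$ identical hard convex particles which translate, rotate and collide elastically, without friction, on the flat two-torus. For discs the translational motion is ergodic by the work of Sinai and Sim\'anyi, and since Maxwell one expects a departure from roundness to draw the rotations into the same equilibrium. We prove that, for every $N$ and almost every sufficiently small perimeter, \emph{every} shape close enough to the disc gives a non-ergodic gas. Ellipses of small eccentricity are included. On a set of positive measure, filled by KAM tori, one particle keeps nearly all the energy in its rotation for all time.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

After deriving the velocity distribution in a gas of elastic spheres, Maxwell turned to elastic bodies of other shapes \cite[Part III]{Max}. Smooth spheres cannot alter one another's spin. Collisions of non-spherical bodies do exert torques, and Maxwell concluded that the energy is then shared equally by rotational and translational degrees of freedom. This disagreed with the measured specific heats, and Kelvin \cite{Kel} later questioned the dynamical assumption behind equipartition. Today that assumption is expressed as ergodicity of the Liouville measure.

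For discs and spheres on a torus, with the spins left out, ergodicity is the Boltzmann--Sinai hypothesis. It was proved for two discs by Sinai \cite{Sin}, for two spheres by Sinai and Chernov \cite{SC}, and in general by Sim\'anyi \cite{Sim03}, \cite{Sim13}, at the end of a long development surveyed in \cite{Sim15}. A gas of non-spherical bodies is again a billiard \cite{Cow}, and Saint-Raymond and Wilkinson \cite{SW} have studied collision invariants for such bodies. Its boundary, however, is not semi-dispersing, so that the theory of hard balls does not apply. To our knowledge, the ergodicity of such a gas on a torus has not been decided for any smooth strictly convex shape other than the ball, even for two ellipses.

The closest negative results concern other modifications of the hard ball model. If the hard core is replaced by a smooth potential, stable islands can appear, as shown by Turaev and Rom-Kedar \cite{TR} for planar billiards, by Donnay \cite{Don} for two particles, and by Rom-Kedar and Turaev \cite{RT} for $N$ particles under non-degeneracy conditions. If the discs are made rough, there are linearly stable periodic orbits, found by Wojtkowski \cite{Woj} and studied further by Cox, Feres and Zhang \cite{CFZ}.

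Here we keep the collisions hard and frictionless, and change only the shape. A planar particle of unit mass is described by its support function $p$ about the centre of mass and by its moment of inertia $J$. Its perimeter is $2\pi r$, where $r$ is the mean value of $p$. Let $\mathcal P_r$ be the set of particles $(p,J)$ of perimeter $2\pi r$, with the $C^\infty$ topology on $p$. The constant function $p=r$ is the disc.

\begin{theo}\label{thm:main}
For every $N\ge2$ there is $r_0>0$ with the following property. For almost every $r\in(0,r_0)$ and every $J_0>0$, the disc $(r,J_0)$ has a neighbourhood $\mathcal U\subset\mathcal P_r$ such that, for every particle in $\mathcal U$, the gas of $N$ copies of this particle on $\R^2/\Z^2$ is not ergodic on any positive energy level, after reduction by the translations.
\end{theo}

No non-degeneracy is required of the shape. The theorem applies in particular to all homogeneous ellipses of perimeter $2\pi r$ and small eccentricity, and to all discs whose centre of mass is slightly displaced. For $p=r$ it is trivial, since every spin is conserved. For the other shapes it follows from a more precise statement, which also shows how far equipartition can fail.

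\begin{theo}\label{thm:tori}
The neighbourhood $\mathcal U$ and a constant $C$ can be chosen so that the following holds whenever $(p,J)\in\mathcal U$ and $\eps:=\max p'-\min p'>0$. On each positive energy level, some Poincar\'e map of the reduced gas has a set of positive measure of invariant quasi-periodic tori. Along the corresponding orbits, the rotation of one fixed particle carries at all times a fraction at least $1-C\eps$ of the total energy.
\end{theo}

The Liouville average of this fraction is $1/(3N-2)$. We stress that the gas is planar and dilute, that $\mathcal U$ depends on $N$ and $r$, and that the invariant set we find has very small measure.

The proof starts from a periodic orbit of the gas of discs, which is strongly unstable. We let one particle spin with an angular velocity of order roughly $\eps^{-1/2}$, in resonance with this orbit. Its partners then see a disc whose radius vibrates with negligible amplitude and small velocity, but with large acceleration. At the scale $\eps^{1/2}$, each collision adds a nonlinear kick to the linearized flow, much as in the reduction of the Fermi--Ulam model to the standard map \cite{LL}. By choosing the number of turns per period we can prescribe the phases of all these kicks. We use the phases as controls, to make the orbit elliptic and to give it a non-degenerate twist. Stabilization by a suitable sequence of kicks is familiar from strong focusing in accelerators \cite{CS}. Unlike the freezing of fast degrees of freedom by averaging \cite{BGG}, the resulting confinement is resonant and lasts forever.

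The article is arranged as follows. Section \ref{sec:model} sets up the model. Section \ref{sec:orbit} constructs the periodic orbit of discs. In Section \ref{sec:return} we calculate the return map near this orbit and approximate it by a model map, for which an elliptic fixed point is found in Section \ref{sec:elliptic}. Section \ref{sec:KAM} states a KAM theorem with parameters, and Section \ref{sec:tori} uses it to prove both theorems.

\section{Formulations: The Gas and the Small Parameter}\label{sec:model}

\subsection{The Gas of $N$ Rigid Particles}
Put $\Sc=\R/2\pi\Z$. The particles are numbered $0,\dots,N-1$. Particle $i$ has centre of mass $x_i\in\R^2/\Z^2$, orientation $\theta_i\in\Sc$, velocity $v_i$ and angular velocity $\varpi_i$. The energy is $\frac12\sum(|v_i|^2+J\varpi_i^2)$. For two nearby particles, with $z=x_i-x_j$, the gap between them is
\[
g=\max_{\psi\in\Sc}\bigl\{z\cdot(\cos\psi,\sin\psi)-p(\psi+\pi-\theta_i)-p(\psi-\theta_j)\bigr\}.
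\]
The motion is free while all gaps are positive. When one gap vanishes, the momenta $v_i$, $v_j$, $J\varpi_i$, $J\varpi_j$ jump respectively by
\begin{equation}\label{eq:law}
\mathcal I\,\nabla_zg,\quad-\mathcal I\,\nabla_zg,\quad\mathcal I\,\partial_{\theta_i}g,\quad\mathcal I\,\partial_{\theta_j}g,
\qquad\text{where }\ 
\mathcal I=\frac{-2\dot g}{2+\bigl((\partial_{\theta_i}g)^2+(\partial_{\theta_j}g)^2\bigr)/J}
\end{equation}
and $\dot g$ is taken before the collision. This is specular reflection in the kinetic metric. The orbits constructed below have only isolated, binary, transversal collisions.

As usual, we set $\sum v_i=0$ and take the positions modulo a common translation. Ergodicity refers to the Liouville measure on an energy level of this reduced system. All positive levels are equivalent by a rescaling of time, so we are free to choose the energy.

\subsection{The Small Parameter: Deviation from the Disc}\label{sub:small}
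Fix $r$ and $J_0$, and put $\rho=2r$. Since $\mathcal P_r$ is metrizable, Theorem \ref{thm:tori} is equivalent to the following assertion. For some $C=C(N,r,J_0)$, in any sequence of particles with $p\ne r$ converging to $(r,J_0)$, all but finitely many members satisfy its conclusion. We fix such a sequence, omit its index, and write
\[
p=r+\eps h,\qquad\mu=\sqrt\eps,\qquad\int_\Sc h=0,\qquad\max h'-\min h'=1 .
\]

The functions $h$ need not converge. Call a sequence of numbers \emph{moderate} if it is $O(\eps^{-a})$ for every $a>0$. We have $\|p-r\|_{C^1}\le C\eps$, and $\|p-r\|_{C^l}$ is bounded for every $l$. By interpolation, $\|p-r\|_{C^k}=O(\eps^{1-(k-1)/(l-1)})$ for $1\le k<l$. Hence \emph{each norm $\|h\|_{C^k}$ is moderate}.

We write $\Ot(\eps^a)$ for a function each of whose $C^k$ norms is at most $\eps^a$ times a moderate number. For $z=|z|(\cos\alpha,\sin\alpha)$ with $|z|$ near $\rho$, the maximum defining $g$ is non-degenerate and is attained at $\psi=\alpha+\Ot(\eps)$. Therefore
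\begin{equation}\label{eq:gap}
g=|z|-\rho-\eps h(\alpha+\pi-\theta_i)-\eps h(\alpha-\theta_j)+\Ot(\eps^2).
\end{equation}

\section{A Periodic Orbit of the Gas of Discs}\label{sec:orbit}

Let $m\equiv3\pmod 6$ be a positive integer; it will be fixed in Subsection \ref{sub:steer} as an absolute constant. We call a vector $t\in\R^d$ \emph{Diophantine} if, for some $C$, we have $\operatorname{dist}(k\cdot t,\Z)\ge C^{-1}|k|^{-C}$ for all $k\in\Z^d\setminus\{0\}$. Put $z_j=x_0-x_j$.

\begin{prop}\label{prop:orbit}
For all small $\rho>0$ there is a motion $\gamma$ of $N$ discs of diameter $\rho$, with zero total momentum and of period $1$ modulo translations, with the following properties.
\begin{enumerate}
\item[(i)] The collisions in one period occur at distinct times $t_\nu\in(0,1)$. They form $N-1$ successive groups $B_1,\dots,B_{N-1}$, called \emph{bursts}. The burst $B_j$ consists of $m$ collisions between the discs $0$ and $j$.
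\item[(ii)] At each collision the relative velocity turns counterclockwise by an angle within $1/20$ of $2\pi/3$. The distances travelled by $z_j$ between successive collisions of $B_j$ have positive limits as $\rho\to0$.
\item[(iii)] For almost every small $\rho$, the vector $(t_\nu)\in\R^{m(N-1)}$ is Diophantine.
\end{enumerate}
\end{prop}

The proof occupies this section. We continue the orbit from a chain of collisions of point particles, a method developed in general by Bolotin \cite{Bol}.

\subsection{Lattice Vectors}
For $1\le j<N$ and $1\le\nu<m$ we choose primitive vectors $k_{j,\nu}\in\Z^2$ such that
\begin{itemize}
\item $k_{j,\nu}\equiv(1,0)\pmod2$, and its argument is within $1/50$ of $2\pi\nu/3$;
\item the number $1$ and the lengths $|k_{j,\nu}|$ are linearly independent over $\Q$.
\end{itemize}
They can be chosen one at a time in the form $(a,\pm2^i)$ with $a$ odd. Take a prime $\mathsf p\equiv1\pmod4$ dividing none of the earlier squared lengths. The odd solutions of $a^2+4^i\equiv\mathsf p\pmod{\mathsf p^2}$ contain a progression of step $2\mathsf p^2$, so for large $i$ one of them gives an admissible direction. The squared lengths then have distinct square-free parts, all different from $1$, which gives the independence. As $m-1$ is even, $\sum_\nu k_{j,\nu}\in2\Z^2$.

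Next let $k_0=(a^2-1,2a)$ with $a$ large and even. This vector is primitive and nearly horizontal, and its length $L=a^2+1$ is an integer. Put
\[
D_j=\sum_\nu|k_{j,\nu}|,\qquad W_j=L+\frac12D_j+\frac12\sum_{i=1}^{N-1}D_i .
\]
Let $\mathbb F$ be the number field generated by the $|k_{j,\nu}|$. As $L\to\infty$, the elements $L|k_{j,\nu}|/W_j$ of $\mathbb F$ converge to $|k_{j,\nu}|$ in the finite-dimensional algebra $\mathbb F\otimes_\Q\R$. Linear independence is an open condition there. So, for large $L$,
\begin{equation}\label{eq:indep}
1\text{ and the numbers }|k_{j,\nu}|/W_j\text{ are linearly independent over }\Q .
\end{equation}

\subsection{Construction of the Orbit}
Fix $j$ and a unit vector $e$ near $k_0/L$. We look for unit vectors $e_\nu,n_\nu$ and lengths $\ell_\nu>0$ such that $e_0=e_m=e$ and
\[
n_\nu=\frac{e_\nu-e_{\nu-1}}{|e_\nu-e_{\nu-1}|}\quad(1\le\nu\le m),\qquad
\ell_\nu e_\nu=k_{j,\nu}+\rho(n_{\nu+1}-n_\nu)\quad(1\le\nu<m).
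\]
For $\rho=0$ the solution is explicit, and the implicit function theorem continues it analytically in $(\rho,e)$. The points $k_{j,1}+\dots+k_{j,\nu-1}+\rho n_\nu$ are the reflection points of a billiard path off the discs of radius $\rho$ centred at $\Z^2$. The path enters and leaves in the direction $e$.

Let $z_j$ follow this path at constant speed, while the centre of mass of the pair moves freely. Put
\[
d_j(e)=\Bigl(\sum_\nu\ell_\nu\Bigr)e-\rho(n_m-n_1).
\]
Both discs leave the burst with the velocities they had before it. Compared with free motion, disc $0$ has been displaced by $-d_j/2$ and disc $j$ by $d_j/2$, modulo $\Z^2$. Here we use $\sum_\nu k_{j,\nu}\in2\Z^2$.

Outside the bursts, let $v_0-v_j=w_j$ and $\sum v_i=0$. If every burst occurs once in unit time, the motion closes up modulo translations provided that
\[
w_j=k_0+\frac12d_j\Bigl(\frac{w_j}{|w_j|}\Bigr)+\frac12\sum_{i=1}^{N-1}d_i\Bigl(\frac{w_i}{|w_i|}\Bigr),\qquad1\le j<N .
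\]
For $\rho=0$ this is solved by $w_j=W_jk_0/L$, and the derivative of the right-hand side with respect to $(w_i)$ is $O(1/L)$. We fix $L$ large. The solution then continues analytically in $\rho$.

The initial position of disc $j$ is still free, and we use it to make $B_j$ begin at a prescribed time $s_j$. We take $s_j$ independent of $\rho$ and within $1/(10N)$ of $j/N$. The bursts last a time $O(1/L)$, so they do not overlap. Property (ii) holds by construction.

\subsection{Absence of Other Collisions}
First let $\rho=0$. Consider the auxiliary motion in which, during each burst, both discs of the pair are replaced by their centre of mass. It agrees modulo $\Z^2$ with the true motion for every disc not currently in a burst. In the auxiliary motion $z_j=a_j(t)k_0/L$ modulo $\Z^2$, with $a_j(t)\in\R/L\Z$. Since $k_0$ is primitive, such a point lies in $\Z^2$ only when $a_j(t)=0$.

The function $a_j$ vanishes during $B_j$. At other times its derivative is $W_j$ or $W_j-W_i/2$, hence positive, and its total increase over a period is $L$. So the discs $0$ and $j$ do not meet outside the bursts. During $B_j$ they meet only as prescribed, because the $k_{j,\nu}$ are primitive. Moreover $a_j(t)=L(t-s_j)+O(1)$, uniformly in $L$. Thus $a_i\ne a_j$ for $i\ne j$, and the discs $i,j\ge1$ do not meet outside $B_i$ and $B_j$.

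It remains to consider, during $B_i$, the position of disc $0$ or disc $i$ relative to a third disc $j$. It describes a fixed polygonal line translated by $(s_i-s_j)w_j$. No side of this line is parallel to $w_j$, because no $k_{i,\nu}$ is parallel to $k_0$. Hence it avoids $\Z^2$ for all but finitely many values of $s_i-s_j$, which we exclude.

For small $\rho>0$, continuity rules out further collisions away from the prescribed ones. Near a prescribed collision, $z_j$ moves along two rays leaving a convex disc, so there are none there either. This proves (i).

\subsection{Diophantine Property of the Collision Times}
At $\rho=0$ the vector $t=(t_\nu)$ is related by an invertible integer matrix to the vector formed by the $s_j$ and the algebraic numbers in \eqref{eq:indep}. Integer combinations not involving the $s_j$ are bounded below by Liouville's inequality. The others are bounded below for almost all $(s_j)$, by the Borel--Cantelli lemma. We fix $(s_j)$ so that $t(0)$ is Diophantine.

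The functions $1$ and $t_\nu(\rho)$ span a finite-dimensional space of analytic functions on an interval $[0,\rho_0]$. By compactness there are $\iota\ge1$ and $c>0$ such that each $f$ in this space satisfies $\max_{i\le\iota}|f^{(i)}(\rho)|\ge c\sup|f|$ at every $\rho$. The standard sublevel estimate (see \cite[\S3]{KM}) then gives
\[
\operatorname{Leb}\{\rho:|f(\rho)|\le\delta\sup|f|\}\le C\delta^{1/\iota}.
\]
Apply this to $f=k\cdot t(\rho)+l$, with $k\ne0$ integral and $l\in\Z$. Here $\sup|f|\ge|f(0)|\ge C^{-1}|k|^{-C}$, and only $O(|k|)$ values of $l$ matter. Taking for $\delta$ a large negative power of $|k|$ and using Borel--Cantelli again, we obtain (iii). \qed

\section{Calculation of the Return Map}\label{sec:return}

From now on $\rho=2r$ is a small value for which (iii) holds.

\subsection{The Linearized Flow of the Discs}
Variations of the positions and velocities of the discs form the symplectic space
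\[
V=\Bigl\{u=(\xi,\eta)\in\R^{2N}\times\R^{2N}:\ \sum\xi_i=\sum\eta_i=0\Bigr\},\qquad\omega_V=\sum d\eta_i\wedge d\xi_i .
\]
We identify $u\in V$ with the solution of the linearized equations along $\gamma$ that equals $u$ at time $0$. Let $M_0\in\Sp(V)$ be the monodromy, and put $\zeta_j=\xi_0-\xi_j$.

For $\nu\in B_j$, let $n_\nu=(\cos\alpha_\nu,\sin\alpha_\nu)$ be the unit vector from disc $j$ to disc $0$, and let $b_\nu>0$ be the normal component of the outgoing relative velocity. The linear form
\[
\tau_\nu(u)=b_\nu^{-1}\,n_\nu\cdot\zeta_j(t_\nu+0)
\]
measures how much earlier the collision $\nu$ occurs. Its Hamiltonian vector field is a constant vector $X_\nu\in V$. We denote by $\exp f$ the time-one map of a Hamiltonian $f$. Thus $\exp U(\tau_\nu)$ sends $u$ to $u+U'(\tau_\nu(u))X_\nu$.

Let $V_j\subset V$ be the four-dimensional symplectic subspace on which $(\xi_j,\eta_j)=-(\xi_0,\eta_0)$ and all other components vanish. Free flight preserves $V_j$ and its symplectic complement, and the collisions of $B_j$ act only on $V_j$. To describe this action, take an orthonormal frame whose first vector points along the relative velocity, and reflect it at each collision. Write $\zeta_j=(\sx,\sy)$ in this frame, as a function of the distance travelled by $z_j$. Both coordinates are continuous, and affine between collisions. The jumps $\Delta$ of their slopes are given by the mirror formula \cite[Chapter 3]{CM}:
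\begin{equation}\label{eq:jacobi}
(\Delta\sx)_\nu=0,\qquad(\Delta\sy)_\nu=\frac{2\sy_\nu}{\rho\cos\phi_\nu},
\end{equation}
where $n_\nu=(\cos\phi_\nu,\sin\phi_\nu)$ in the outgoing frame.

By Proposition \ref{prop:orbit}(ii), $|\phi_\nu|$ is within $1/40$ of $\pi/6$. The signs of the $\phi_\nu$ alternate within a burst, since each reflection reverses the orientation of the frame. Also $b_\nu=|w_j|\cos\phi_\nu$, so that
\begin{equation}\label{eq:b}
\max_{B_j}b_\nu\le1.1\min_{B_j}b_\nu .
\end{equation}

\subsection{The Model Map}
For $\lambda\in\R$ and $\beta\in\Sc^{m(N-1)}$, define a symplectic map of $V$ by
\begin{equation}\label{eq:model}
F_{\lambda,\beta}=M_0\circ\prod_\nu\exp\bigl(b_\nu h(\beta_\nu+\lambda\tau_\nu)\bigr).
\end{equation}
In all such products, earlier collisions act first. Below, $\theta$ and $\varpi$ denote the orientations and angular velocities of the particles $1,\dots,N-1$.

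\begin{prop}\label{prop:return}
There is $a>0$ with the following property. Let $\lambda$, $\beta$ and $u_*\in V$ be given for each particle of our sequence, with $|\lambda|\ge1$ and with $|\lambda|$, $|u_*|$ moderate. Then, for small $\eps$, the gas has a Poincar\'e map on some energy level, defined in suitable coordinates for $|u-u_*|\le1$, $\theta\in\Sc^{N-1}$, $\varpi\in[1,2]^{N-1}$, of the form
\begin{equation}\label{eq:return}
\begin{aligned}
u&\mapsto F_{\lambda,\beta}(u)+\Ot(\eps^a),\\
\theta&\mapsto\theta+\varpi+\Ot(\eps^a),\\
\varpi&\mapsto\varpi+\frac\eps J\bigl(\partial_\theta\Theta(\theta,\varpi)+\Ot(\eps^a)\bigr),
\end{aligned}
\end{equation}
where $\Theta=-\sum_j\sum_{\nu\in B_j}b_\nu h(\alpha_\nu-\theta_j-\varpi_jt_\nu)$. It is exact symplectic for $\eps\omega_V+J\,d\varpi\wedge d\theta$. Throughout the motion, the fraction of the energy outside the rotation of particle $0$ is at most $C(N,r,J_0)\,\eps$.
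\end{prop}

\begin{proof}
\emph{Choice of the resonance.} Since $t=(t_\nu)$ is Diophantine, there are $C,a_0>0$ such that the points $2\pi qt$, for $q$ in any interval of $K$ integers, are $CK^{-a_0}$-dense in $\Sc^{m(N-1)}$. Indeed, the average of $e^{2\pi iq\,k\cdot t}$ over the interval is $O(|k|^C/K)$ for $k\ne0$. By Fourier expansion, a smooth bump of width $\delta$ and mean $1$ has average $1+O(\delta^{-C'}/K)$ over these points, so one of them lies in its support once $K\gg\delta^{-C'}$.

Taking $K\approx\eps^{-1/4}$, we find an integer $q$ such that $\Omega=2\pi q$ satisfies
\begin{equation}\label{eq:q}
\mu\Omega=\lambda+O(\eps^a),\qquad\alpha_\nu+\pi-\Omega t_\nu=\beta_\nu+O(\eps^a)\pmod{2\pi}
\end{equation}
for all $\nu$, with a fixed $a\in(0,1/4]$.

Let the total energy be $\frac12J\Omega^2$ plus the energy of $\gamma$. Take the section $\theta_0=0$, with $\varpi_0$ of the sign of $\Omega$, and follow the motion until $\theta_0=2\pi q$. On the section, write the translational variables as $\gamma(0)+\mu u$. This return map is exact symplectic, like any Poincar\'e map of a billiard at fixed energy, and the symplectic form restricts to the stated one. The energy relation gives $\varpi_0^2=\Omega^2+\Ot(1)$, so $\varpi_0=\Omega+\Ot(\mu)$.

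\emph{One collision.} Write the translational variables at time $t$ as $\gamma(t)+\mu(\xi,\eta)$. Between collisions, $(\xi,\eta)$ obeys the linearized equations exactly. Suppose that $(\xi,\eta)=\Ot(1)$ just before the collision $\nu\in B_j$. Let $\zeta$ be the value of $\zeta_j$ extrapolated to the time $t_\nu$. At time $t_\nu-\mu\tau$, formula \eqref{eq:gap} gives
\[
g=\mu\,(n_\nu\cdot\zeta+b_\nu\tau)+\Ot(\mu^2).
\]
So the collision occurs at $\tau=-b_\nu^{-1}n_\nu\cdot\zeta+\Ot(\mu)$. Reflection reverses $n_\nu\cdot\zeta$, so this is the current value of $\tau_\nu$ up to $\Ot(\mu)$. At that moment, by \eqref{eq:q},
\[
\alpha+\pi-\theta_0=\alpha_\nu+\pi-\Omega t_\nu+\mu\Omega\tau+\Ot(\mu)=\beta_\nu+\lambda\tau_\nu+\Ot(\eps^a).
\]
Furthermore $\nabla_zg=z/|z|+\Ot(\eps)$, and \eqref{eq:law} becomes
\[
\mathcal I=-\frac z{|z|}\cdot(v_0-v_j)-\eps\Omega\,h'(\alpha+\pi-\theta_0)+\Ot(\eps).
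\]
The first term is the impulse for discs. It acts on $(\xi,\eta)$ by the linearized collision, up to $\Ot(\mu)$. The second term adds $\mp\lambda h'(\beta_\nu+\lambda\tau_\nu)n_\nu+\Ot(\eps^a)$ to $\eta_0$ and $\eta_j$ respectively. This is the factor of index $\nu$ in \eqref{eq:model}. In particular $(\xi,\eta)=\Ot(1)$ after the collision. Finally, $\varpi_0$ changes by $\Ot(\eps)$, and $J\varpi_j$ changes by
\[
\eps b_\nu h'(\alpha_\nu-\theta_j-\varpi_jt_\nu)+\Ot(\eps\mu),
\]
where $\theta_j,\varpi_j$ are the initial values.

\emph{One period.} Near a collision of $\gamma$, the rotations contribute only $\Ot(\mu)$ to $\dot g$. Hence $g$ is strictly decreasing before the impact and strictly increasing after it, and there is exactly one impact. Elsewhere the gaps are bounded below. The return time is $1+\Ot(\mu)/\Omega=1+\Ot(\mu^2)$, and the difference from $1$ changes $u$ by $\Ot(\mu)$. Composing the collisions gives \eqref{eq:return}.

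The energy outside the rotation of particle $0$ is bounded, while the total energy is at least $J/(3\eps)$. This gives the last assertion.
\end{proof}

\subsection{Fixed Points with Prescribed Phases}
The freedom in $\beta$ lets us prescribe the phases at a fixed point, subject to a balance of torques in each burst.

\begin{lem}\label{lem:fixed}
Let $\lambda\in\R$, and let the phases $\psi_\nu\in\Sc$ satisfy
\begin{equation}\label{eq:torque}
\sum_{\nu\in B_j}b_\nu h'(\psi_\nu)=0\qquad(1\le j<N).
\end{equation}
Then, for some $\beta$, the map $F_{\lambda,\beta}$ has a fixed point $u_*$ with $|u_*|\le C|\lambda|$, and in coordinates centred at $u_*$ it equals
\begin{equation}\label{eq:centred}
F=M_0\circ\prod_\nu\exp U_\nu(\tau_\nu),\qquad
U_\nu(\tau)=b_\nu\bigl(h(\psi_\nu+\lambda\tau)-h(\psi_\nu)-\lambda\tau h'(\psi_\nu)\bigr).
\end{equation}
\end{lem}

\begin{proof}
Let $u\in\ker(M_0-1)$. We use the monotone quantity $\sum\xi_i\cdot\eta_i$ from the theory of dispersing billiards. Its derivative is $|\eta|^2$, and by \eqref{eq:jacobi} it jumps at each collision by a positive multiple of $\sy_\nu^2$. By periodicity, $\eta=0$ and all $\sy_\nu=0$. So $\sx$ is constant along $B_j$, and $\tau_\nu(u)=\sx/|w_j|$ does not depend on $\nu\in B_j$.

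By \eqref{eq:torque}, the vector $X=\lambda\sum b_\nu h'(\psi_\nu)X_\nu$ is therefore symplectically orthogonal to $\ker(M_0-1)$. Hence $X=(M_0^{-1}-1)u_*$ for some $u_*$ with $|u_*|\le C|\lambda|$. Put
\[
\beta_\nu=\psi_\nu-\lambda\tau_\nu\Bigl(u_*+\lambda\sum_{i<\nu}b_ih'(\psi_i)X_i\Bigr).
\]
Along the orbit of $u_*$ the arguments of $h$ are then the $\psi_\nu$, and $F_{\lambda,\beta}(u_*)=M_0(u_*+X)=u_*$.
\end{proof}

We call $\kappa_\nu=b_\nu\lambda^2h''(\psi_\nu)$ the \emph{stiffness} of the collision $\nu$. The linear part of $\exp U_\nu(\tau_\nu)$ is the transvection
\[
T_\nu=T_{X_\nu}(\kappa_\nu):\ u\mapsto u+\kappa_\nu\tau_\nu(u)X_\nu .
\]
We define $T_Z(\kappa)$ in the same way for any vector $Z$. For symplectic $S$ we have $ST_Z(\kappa)=T_{SZ}(\kappa)S$.

\section{Elliptic Fixed Points of the Model Map}\label{sec:elliptic}

Call $M\in\Sp(V)$ \emph{non-resonant elliptic} if it is symplectically conjugate to a product of plane rotations whose angles $\omega^0_i$, together with $2\pi$, are rationally independent. A symplectic germ with linear part $M$ has a Birkhoff normal form $\exp(\omega^0\cdot I+\frac12I\cdot\mathcal BI+\cdots)$. For fixed $M$, the \emph{twist matrix} $\mathcal B$ is a polynomial function of the $3$-jet of the germ.

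In this section, $C$ and $c$ denote positive constants depending only on $N$ and $\rho$.

\begin{prop}\label{prop:elliptic}
If $\rho$ is small, there is a non-resonant elliptic $M\in\Sp(V)$ with the following property. Let $h\in C^\infty(\Sc)$ satisfy $\max h'-\min h'=1$ and $\|h\|_{C^4}\le H$, where $H\ge2$. Then there are $\lambda,\beta$ and a fixed point $u_*$ of $F_{\lambda,\beta}$ such that
\[
1\le|\lambda|\le H^C,\qquad|u_*|\le H^C,\qquad DF_{\lambda,\beta}(u_*)=M,\qquad|\det\mathcal B|\ge1 .
\]
\end{prop}

\subsection{The Target Map}
The $\zeta_j=(\zeta_{j,1},\zeta_{j,2})$ and the momenta $-\eta_j$, for $1\le j<N$, are Darboux coordinates on $V$. In each of the two directions of the plane, the kinetic energy has the matrix $\mathsf T=1+\mathbf 1\mathbf 1^{\top}$ of size $N-1$, where $\mathbf 1=(1,\dots,1)^\top$. Let $\Phi$ be free flight for unit time. For $\varsigma>0$ and $\mathsf k_j=(17N)^j$, put
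\[
G_j=\exp\Bigl(\frac{\varsigma\mathsf k_j}2\bigl(\zeta_{j,1}^2+4\zeta_{j,2}^2\bigr)\Bigr),\qquad
M=\Phi\,G_{N-1}\cdots G_1,\qquad\Xi=\zeta_{1,1}+\zeta_{1,2}.
\]
The map $G_j$ acts only on $V_j$. The factor $4$ places the modes of $M$ near $1:2$ resonances, which makes the twist easy to compute.

\begin{lem}\label{lem:target}
For a suitable $\varsigma>0$, the map $M$ is non-resonant elliptic, and $M\circ\exp\Xi^3$ has an invertible twist matrix.
\end{lem}

\begin{proof}
Let $a_1^2\le\dots\le a_{N-1}^2$ be the eigenvalues of $\mathsf T\operatorname{diag}(\mathsf k_j)$, with $a_i>0$. Since $1\le\mathsf T\le N$, we have $\mathsf k_i\le a_i^2\le N\mathsf k_i$, so $a_{i+1}>4a_i$. An eigenvector $v$ satisfies $(a_i^2-\mathsf k_j)v_j=\sum_l\mathsf k_lv_l$ for all $j$. If this sum vanished, $v$ would have just one non-zero entry, and then the sum would not vanish. So no entry of $v$ is zero.

The map $M$ thus splits into modes $(x,v)\mapsto(x+v-\varsigma a^2x,\ v-\varsigma a^2x)$, with $a=a_i$ or $a=2a_i$. For small $\varsigma$ they are elliptic, with angles
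\[
\omega_i=2\arcsin(a_i\sqrt\varsigma/2),\qquad\omega_i'=2\arcsin(a_i\sqrt\varsigma).
\]
As functions of $\sqrt\varsigma$, these vanish at $0$ and have distinct radii of convergence. They are therefore linearly independent together with the constants, and $M$ is non-resonant for all but countably many small $\varsigma$.

In the action-angle variables of a mode, $x=(2I/\sin\omega)^{1/2}\cos\varphi$. Hence $\Xi$ is a sum over all modes of terms $\varsigma^{-1/4}(\mathrm{const}+o(1))\sqrt I\cos\varphi$, with non-zero constants. Write $\Xi^3=\sum_k\mathcal C_k(I)e^{ik\cdot\varphi}$. The cubic term is removed by a Hamiltonian $\chi$ with Fourier coefficients $\pm\mathcal C_k/(e^{ik\cdot\omega^0}-1)$, and this leaves $\pm\frac12\{\chi,\Xi^3\}$ in degree four. Averaging gives the usual formula
\[
\frac12I\cdot\mathcal BI=\pm\frac14\sum_k\cot\Bigl(\frac{k\cdot\omega^0}2\Bigr)\,k\cdot\partial_I|\mathcal C_k|^2,
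\]
in which $k=(k_i,k_i')_i$ has $\ell^1$-norm $1$ or $3$.

Given $k$, let $i$ be the largest index with $(k_i,k_i')\ne0$. If $k_i+2k_i'\ne0$, then $|k\cdot\omega^0|\ge c\sqrt\varsigma$, because $a_i>4a_{i-1}$. Such a term is $O(\varsigma^{-2})$. Otherwise $(k_i,k_i')=\pm(2,-1)$ and all other entries vanish. Since $2\omega_i-\omega_i'=-\frac14a_i^3\varsigma^{3/2}(1+o(1))$, we obtain
\[
\varsigma^3\,I\cdot\mathcal BI\longrightarrow\sum_ic_i\,(4I_iI_i'-I_i^2)\qquad(\varsigma\to0)
\]
with all $c_i\ne0$. This quadratic form is non-degenerate.
\end{proof}

We fix this $\varsigma$. Our aim is to choose the phases so that a rescaling of $F$ has the linear part $M$, and nearly the same $3$-jet as $M\circ\exp\Xi^3$.

\subsection{Control of the Linearized Flow in a Burst}\label{sub:steer}
Factoring out free flight, we write $M_0=\Phi A_{N-1}\cdots A_1$, where $A_j$ acts only on $V_j$. For $\nu\in B_j$, the form $\tau_\nu\circ(A_{j-1}\cdots A_1)^{-1}$ depends only on the $V_j$-component. \emph{For the rest of this section}, $\tau_\nu$ denotes this form, $X_\nu\in V_j$ its Hamiltonian vector, and $T_\nu$ the corresponding transvection. Then \eqref{eq:centred} reads
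\begin{equation}\label{eq:split}
F=\Phi\circ\prod_j\Bigl(A_j\circ\prod_{\nu\in B_j}\exp U_\nu(\tau_\nu)\Bigr).
\end{equation}
When we discuss successive collisions of one burst, we number them $1,2,\dots$. With a relation $\sum f_iX_i=0$ among them we associate the numbers
\[
o_i=\tau_i\Bigl(\sum_{l<i}f_lX_l\Bigr).
\]

\begin{lem}\label{lem:five}
Let $\rho$ be small. For any five successive collisions of a burst, the relations $\sum_{i=1}^5f_iX_i=0$ form a line. It is spanned by a relation in which no $f_i$ vanishes, $f_2f_3<0$, and $o_2,o_3,o_4>0$.

Consequently, any four successive vectors $X_\nu$ form a basis of $V_j$, and $\tau_{\nu+1}(X_\nu)=-\tau_\nu(X_{\nu+1})\ne0$.
\end{lem}

\begin{proof}
Adding $f_iX_i$ means applying a kick along $n_i$ at the collision $i$. A relation thus corresponds to a solution of
\[
(\Delta\sx)_i=\hat f_i\cos\phi_i,\qquad(\Delta\sy)_i=\frac{2\sy_i}{\rho\cos\phi_i}+\hat f_i\sin\phi_i\qquad(1\le i\le5)
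\]
which vanishes up to the first collision and from the fifth on. Here $\hat f_i$ is a negative multiple of $f_i$, and $b_io_i=\sx_i\cos\phi_i+\sy_i\sin\phi_i$. Eliminating the $\hat f_i$, we get
\[
\sy_2=\sx_2\tan\phi_1,\qquad\sy_4=\sx_4\tan\phi_5,\qquad
\sy_i=\frac\rho2\bigl(\cos\phi_i\,(\Delta\sy)_i-\sin\phi_i\,(\Delta\sx)_i\bigr)\quad(i=2,3,4).
\]
For small $\rho$, this system has a unique solution for each value of $\sx_3$. Take $\sx_3=1$. All the other unknowns are then $O(\rho)$. If $\ell_i$ is the distance from the collision $i$ to the next, then up to $O(\rho)$
\[
(\Delta\sx)_2=\ell_2^{-1},\qquad(\Delta\sx)_3=-\ell_2^{-1}-\ell_3^{-1},\qquad(\Delta\sx)_4=\ell_3^{-1}.
\]
So $f_2,f_3,f_4$ are non-zero, $f_2f_3<0$, and $o_3>0$. Moreover
\[
\sx_2=-\frac{\rho\sin\phi_2}{2\ell_2\tan\phi_1}\bigl(1+O(\rho)\bigr)>0,\qquad
b_2o_2=\sx_2\,\frac{\cos(\phi_1-\phi_2)}{\cos\phi_1}>0,
\]
since $\phi_1,\phi_2$ have opposite signs and $|\phi_1-\phi_2|$ is close to $\pi/3$. In the same way $\sx_4>0$ and $o_4>0$.

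Finally, $o_2=f_1\tau_2(X_1)$ and $o_4=-f_5\tau_4(X_5)$. Hence $f_1f_5\ne0$, and both consequences follow.
\end{proof}

\begin{lem}\label{lem:steer}
There is an absolute constant $m_0\ge40$ with the following property. For any $m_0$ successive collisions of $B_j$ and any $G\in\Sp(V_j)$, there are stiffnesses with $T_{m_0}\cdots T_1=G$ and $|\kappa_\nu|\le C\|G\|^2$.
\end{lem}

\begin{proof}
We first show that $16$ successive collisions can carry any $u\ne0$ to any $u'\ne0$ in $V_j$. Let $\nu_1\le4$ be the first index with $\tau_{\nu_1}(u)\ne0$, and $\nu_2\ge13$ the last with $\tau_{\nu_2}(u')\ne0$. Consider the non-empty affine space of those $(f_{\nu_1},\dots,f_{\nu_2})$ for which $u+\sum f_\nu X_\nu=u'$. On it, put
\[
\tilde o_\nu=\tau_\nu\Bigl(u+\sum_{l<\nu}f_lX_l\Bigr)=\tau_\nu\Bigl(u'-\sum_{l>\nu}f_lX_l\Bigr).
\]
For $\nu=\nu_1,\nu_2$ this is a non-zero constant. For $\nu_1<\nu\le10$, we may vary $f_{\nu-1}$ and compensate with $f_\nu,\dots,f_{\nu+3}$, and by Lemma \ref{lem:five} this changes $\tilde o_\nu$. For $10<\nu<\nu_2$, we vary $f_{\nu+1}$ and compensate with $f_{\nu-3},\dots,f_\nu$. So at some point of the affine space no $\tilde o_\nu$ vanishes. The stiffnesses $\kappa_\nu=f_\nu/\tilde o_\nu$, with $\kappa_\nu=0$ outside $[\nu_1,\nu_2]$, carry $u$ to $u'$.

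Next, there are non-zero vectors $Z_1,\dots,Z_k\in\R^4$ such that every $G\in\Sp(4,\R)$ is a product $T_{Z_k}(\kappa_k)\cdots T_{Z_1}(\kappa_1)$ with $|\kappa_i|\le C\|G\|^2$. Indeed, ten vectors whose squares span $\operatorname{Sym}^2\R^4$ give a neighbourhood of the identity with bounded $\kappa_i$. A fixed power of this neighbourhood contains the compact group $U(2)$. By the Cartan decomposition it remains to treat positive diagonal matrices, and for these we use, in each symplectic plane,
\[
\begin{pmatrix}s&0\\0&s^{-1}\end{pmatrix}=
\begin{pmatrix}1&s-s^2\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\-s^{-1}&1\end{pmatrix}
\begin{pmatrix}1&s-1\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\1&1\end{pmatrix}.
\]

Put $m_0=17k$, and identify $V_j$ with $\R^4$. Give the collisions $17,34,\dots$ stiffness zero for the moment. By the first step, we can choose the other stiffnesses, independently of $G$, so that $S_i=T_{17i-1}\cdots T_1$ satisfies $S_iZ_i=X_{17i}$ for all $i$. When the stiffnesses $\kappa_{17i}$ are restored, the full product becomes
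\[
S_k\,T_{Z_k}(\kappa_{17k})\cdots T_{Z_1}(\kappa_{17}).
\]
Now apply the second step to $S_k^{-1}G$.
\end{proof}

We call such a group of $m_0$ collisions a \emph{block}, and we fix $m\ge2m_0+17$ with $m\equiv3\pmod6$.

\subsection{Pairs of Large Kicks}\label{sub:bridge}
Stiffnesses much smaller than $\lambda^2$ force $h''(\psi_\nu)$ to be small. Both to balance the torques and to create the twist, we need a few kicks of stiffness comparable to $\lambda^2$. We arrange these in pairs which cancel at the linear level.

A \emph{bridge} is a group of successive collisions $1,\dots,n$ with a relation $\sum f_iX_i=0$ in which $f_1f_n\ne0$ and $o_2,\dots,o_{n-1}\ne0$. Its \emph{inner} collisions $1<i<n$ get the stiffnesses $\kappa_i=f_i/o_i$. The stiffnesses of its \emph{ends} are subject only to
\begin{equation}\label{eq:ends}
\kappa_n=-(f_n/f_1)^2\kappa_1 .
\end{equation}
Let $S_i=T_{i-1}\cdots T_2$, with $S_2=1$. By induction, $S_i(f_1X_1)=\sum_{l<i}f_lX_l$. In particular $S_nX_1=-(f_n/f_1)X_n$ and $o_n=0$. It follows that
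\begin{equation}\label{eq:bridge}
T_n\cdots T_1=S_n,\qquad
\tau_i\circ T_{i-1}\cdots T_1=\tau_i\circ S_i+\kappa_1\frac{o_i}{f_1}\,\tau_1\quad(1<i\le n).
\end{equation}
So $\kappa_1$ does not affect the linear map across the bridge, but it amplifies the nonlinear terms of the inner collisions.

A \emph{short bridge} consists of five collisions with the relation of Lemma \ref{lem:five}. A \emph{long bridge} consists of six collisions. Its relation is that of Lemma \ref{lem:five} for the first five, plus $\sigma$ times that for the last five. Put
\[
Y=10^{-4}/H,\qquad\sigma=c/H,
\]
with $c$ small. In a long bridge $o_5$ and $f_6$ are fixed non-zero multiples of $\sigma$, while the other $f_i$ and $o_2,o_3,o_4$ are close to their non-zero values at $\sigma=0$. Hence
\begin{equation}\label{eq:long}
(f_6/f_1)^2\le\frac Y{2H},\qquad c\le|\kappa_i|\le CH\quad(1<i<6).
\end{equation}

\subsection{Available Phases}
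Replacing $h(\psi)$ by $h(-\psi)$ amounts to changing the signs of $\lambda$ and $\beta$. So we may assume that
\[
A:=\max h'\le1/2,\qquad\min h'=A-1 .
\]
Since $|h''|\le H$, the negative part of $h'$ has integral at least $1/(4H)$. As $h'$ has mean zero, $A\ge1/(8\pi H)$.

Apply the mean value theorem on both sides of a maximum point of $h'$, within its component of $\{h'>0.9A\}$. We get a compact arc $\mathcal A_+$ on which $0.9A\le h'\le A$, with $h''>Y$ at its left end and $h''<-Y$ at its right end. In the same way there is an arc $\mathcal A_-$ on which $h'\le-1/4$ and $h''$ takes every value in $[-Y,Y]$.

For $|y|\le Y$, let $\psi_+(y)$ be the leftmost point of $\mathcal A_+$ at which $h''=y$. Then
\[
\sd(y):=-h'''(\psi_+(y))\ge0 .
\]
The function $\sd$ may be very irregular, since $h''$ may vanish to infinite order. The next lemma is what allows us to treat every shape.

\begin{lem}\label{lem:level}
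For $0<Y_0\le Y$ there is $y_*\in[-Y,Y]$ such that
\[
c\,(Y_0^3/H)^{1/2}\le|y_*|\le C(HY_0)^{1/2},\qquad\sd(y_*)\ge c|y_*|,
\]
and $\sd(y)\le2\max(|y/y_*|,|y_*/y|)^2\,\sd(y_*)$ whenever $0<|y|\le Y$.
\end{lem}

\begin{proof}
The function $\psi_+$ is monotone, with total variation at most $2\pi$. So at some $y\in(Y_0/2,Y_0)$ it is differentiable with $|\psi_+'(y)|\le4\pi/Y_0$. Differentiating $h''(\psi_+(y))=y$ gives $\sd(y)\ge Y_0/4\pi$ there.

Put $w(y)=\min(|y|/Y_0,Y_0/|y|)^2$. Choose $y_*$ at which $\sd w$ is at least half its supremum over $0<|y|\le Y$. Then
\[
\sd(y_*)\,w(y_*)\ge Y_0/32\pi .
\]
The bounds on $|y_*|$ follow from $\sd\le H$. The lower bound on $\sd(y_*)$ follows from $w(y)\le Y_0/|y|$. The last assertion follows from $\sd(y)w(y)\le2\sd(y_*)w(y_*)$.
\end{proof}

\subsection{Choice of the Stiffnesses and Balance of the Torques}
We use two parameters, $Q\ge1$ and $Y_0$, to be fixed at the end. We denote by $\Pi_1$ any bound of the form $CH^C$, and by $\Pi_2$ any bound of the form $C(HQ)^C$. Neither depends on $Y_0$.

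Each burst begins with two long bridges. In $B_1$ these are followed by a block, a short bridge and a second block. In the other bursts they are followed by a single block. All remaining collisions have stiffness zero.

By \eqref{eq:bridge}, the linear map across each bridge is already determined, and it has norm at most $\Pi_1$. We choose the blocks by Lemma \ref{lem:steer} as follows.
\begin{itemize}
\item The first block of $B_1$ is chosen so that the form $\tau_\nu$ of the first collision of the short bridge, composed with all earlier transvections, equals $Q\Xi$. This is possible because $\Sp(V_1)$ is transitive on non-zero linear forms.
\item The last block of each burst is chosen so that $A_j\prod_{\nu\in B_j}T_\nu=G_j$.
\end{itemize}
Apart from the ends of bridges, all stiffnesses are now fixed and bounded by $\Pi_2$. As soon as \eqref{eq:ends} holds in every bridge, \eqref{eq:split} gives $DF(0)=M$.

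Let $y_*$ be given by Lemma \ref{lem:level}, and put $\sd_*=\sd(y_*)$. The second and third collisions of the short bridge have stiffnesses of opposite signs. Let $\nu_*$ be the one whose stiffness has the sign of $y_*$, and define $\lambda>0$ by
\[
\kappa_{\nu_*}=b_{\nu_*}\lambda^2y_* .
\]
Then
\begin{equation}\label{eq:lambda}
c\,(HY_0)^{-1/4}\le\lambda\le C(H/Y_0^3)^{1/4},\qquad\sd_*\ge c\lambda^{-2}.
\end{equation}
In the short bridge, take $\kappa_1=cY\lambda^2$ with $c$ small, and define $\kappa_5$ by \eqref{eq:ends}. If $Y_0\le1/\Pi_2$, then $\lambda\ge1$, and the numbers $y_\nu=\kappa_\nu/(b_\nu\lambda^2)$ defined so far all lie in $[-Y,Y]$.

We now assign the phases. The inner collisions of all bridges, and the ends of the short bridge, get $\psi_\nu=\psi_+(y_\nu)$. By \eqref{eq:long} and Lemma \ref{lem:level},
\begin{equation}\label{eq:third}
0\le-h'''(\psi_\nu)\le\Pi_1\sd_*\quad\text{for inner collisions},\qquad-h'''(\psi_{\nu_*})=\sd_* .
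\end{equation}
A collision outside the bridges will be called \emph{free}. For it we may take a solution of $h''(\psi_\nu)=y_\nu$ in either $\mathcal A_+$ or $\mathcal A_-$.

\begin{lem}\label{lem:balance}
The phases of the free collisions and of the ends of the long bridges can be chosen so that \eqref{eq:torque} and \eqref{eq:ends} hold.
\end{lem}

\begin{proof}
Consider one burst. The ends of its long bridges are the collisions $1,6$ and $7,12$. By \eqref{eq:b}, all its $b_\nu$ lie in an interval $[b,1.1b]$. Let $R$ be the sum of $b_\nu h'(\psi_\nu)$ over its other collisions. Put
\[
R_-=-(b_1+b_7)A-0.9A(b_6+b_{12}),\qquad R_+=(b_1+b_7)(1-A)-A(b_6+b_{12}).
\]
Then $-2.2b<R_-<0$ and $R_+-R_->1.1b$.

If all free phases lie in $\mathcal A_+$, then $R>0$. There are at least $40$ free collisions, and at most $13$ other terms in $R$. So if all free phases lie in $\mathcal A_-$, then $R\le13\cdot0.55b-10b<R_-$. Moving one free phase from $\mathcal A_+$ to $\mathcal A_-$ lowers $R$ by at most $1.1b$. Hence some choice gives $R\in[R_-,R_+]$.

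Let $\psi_1=\psi_7=\psi$ range over an arc joining a maximum point of $h'$ to a minimum point, and let $\psi_6,\psi_{12}$ range over $\mathcal A_+$. We have to solve
\begin{gather*}
R+(b_1+b_7)h'(\psi)+b_6h'(\psi_6)+b_{12}h'(\psi_{12})=0,\\
b_6h''(\psi_6)+(f_6/f_1)^2b_1h''(\psi)=0,\qquad
b_{12}h''(\psi_{12})+(f_{12}/f_7)^2b_7h''(\psi)=0 .
\end{gather*}
The first expression is at least $R-R_-\ge0$ at one end of the range of $\psi$, and at most $R-R_+\le0$ at the other. By \eqref{eq:long}, the second is positive when $\psi_6$ is the left end of $\mathcal A_+$, and negative when it is the right end. The third behaves in the same way with respect to $\psi_{12}$. The Poincar\'e--Miranda theorem gives a solution.
\end{proof}

Lemma \ref{lem:fixed} now provides $\beta$ and a fixed point $u_*$ with linear part $M$.

\subsection{Non-degeneracy of the Twist}
Let $\tilde\tau_\nu$ be $\tau_\nu$ composed with the linear parts of all earlier factors in \eqref{eq:split}, and put $\widetilde U_\nu(\tau)=U_\nu(\tau)-\frac12\kappa_\nu\tau^2$. Moving the linear parts to the left, we get
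\[
F=M\circ\prod_\nu\exp\widetilde U_\nu(\tilde\tau_\nu),\qquad
\widetilde U_\nu(\tau)=\frac{b_\nu}6\lambda^3h'''(\psi_\nu)\tau^3+\frac{b_\nu}{24}\lambda^4h''''(\psi_\nu)\tau^4+\cdots .
\]
By \eqref{eq:bridge}, the forms $\tilde\tau_\nu$ are of three kinds.
\begin{itemize}
\item If $\nu$ is not an inner collision, then $|\tilde\tau_\nu|\le\Pi_2$.
\item If $\nu$ is inner in a long bridge, then $|\tilde\tau_\nu|\le\Pi_1\lambda^2$. This bound does not involve $Q$, because the long bridges come first in their burst, and the earlier bursts contribute the fixed maps $G_i$.
\item If $\nu$ is inner in the short bridge, then $\tilde\tau_\nu=\kappa_1(o_\nu/f_1)Q\,\Xi+O(\Pi_2)$, where $\kappa_1,f_1$ refer to that bridge.
\end{itemize}
For the three collisions of the last kind, put
\[
\Lambda_\nu=\frac{b_\nu}6\lambda^3h'''(\psi_\nu)\Bigl(\frac{\kappa_1o_\nu Q}{f_1}\Bigr)^3,\qquad\Lambda=\sum\Lambda_\nu .
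\]
There is no cancellation in this sum, because $o_\nu>0$ and $h'''(\psi_\nu)\le0$. The term $\nu_*$, together with \eqref{eq:lambda}, gives
\[
|\Lambda|\ge Q^3\lambda^9\sd_*/\Pi_1\ge\lambda^7/\Pi_1 .
\]

Consider the rescaled map $F^\Lambda(u)=\Lambda F(u/\Lambda)$. In it, the cubic Hamiltonians are divided by $\Lambda$ and the quartic ones by $\Lambda^2$. By \eqref{eq:third}, the cubic Hamiltonians of the three kinds become respectively
\[
O(\Pi_2\lambda^{-4}),\qquad O(\Pi_1Q^{-3}),\qquad(\Lambda_\nu/\Lambda)\,\Xi^3+O(\Pi_2\lambda^{-2}).
\]
All the quartic ones become $O(\Pi_2\lambda^{12}\Lambda^{-2})=O(\Pi_2\lambda^{-2})$. The ratios $\Lambda_\nu/\Lambda$ lie in $[0,1]$ and add up to $1$. So $F^\Lambda$ has linear part $M$, and its $3$-jet differs from that of $M\circ\exp\Xi^3$ by
\[
O(\Pi_1Q^{-3}+\Pi_2\lambda^{-2}),
\]
provided this quantity is small.

Take $Q=H^{C_1}$ with $C_1$ large, and then $Y_0=H^{-C_2}$ with $C_2$ large. By \eqref{eq:lambda}, the error is then as small as we wish, uniformly in $H\ge2$. By Lemma \ref{lem:target}, the twist determinant of $F^\Lambda$ is bounded away from zero. The twist matrix of $F$ is $\Lambda^2$ times that of $F^\Lambda$, and $|\Lambda|$ is large, so $|\det\mathcal B|\ge1$. Finally, \eqref{eq:lambda} and Lemma \ref{lem:fixed} give $\lambda,|u_*|\le H^C$. This proves Proposition \ref{prop:elliptic}. \qed

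\section{A KAM Theorem with Parameters}\label{sec:KAM}

The translations and the spins of the particles $1,\dots,N-1$ enter the symplectic form at different scales. We therefore treat the frequencies as parameters, following Moser and P\"oschel \cite{Pos}.

\subsection{The Theorem for Flows}
We use \cite[Theorem B]{Bou}, with Diophantine constant $1$ and exponent $d$. Let $\mathbb B_s$ be the ball of radius $s$ about the origin. For a ball $\mathcal O\subset\R^d$, let $\mathcal O_*$ be the set of $\omega\in\mathcal O$ at distance at least $1$ from the boundary such that $|k\cdot\omega|\ge|k|^{-d}$ for all $k\in\Z^d\setminus\{0\}$. We fix the radius $R_d$ of $\mathcal O$ so large that $\mathcal O_*$ has positive measure wherever the centre lies. This is possible because the excluded slabs have summable widths.

\begin{theo}[Bounemoura]\label{thm:KAM}
Let $d\ge2$ and $l>2(d+1)$. There is $c>0$, independent of the centre of $\mathcal O$, with the following property. Let
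\[
\mathcal H_\omega(\varphi,y)=\omega\cdot y+P(\varphi,y,\omega),\qquad\|P\|_{C^l(\Sc^d\times\mathbb B_1\times\mathcal O)}\le c .
\]
Then there are continuous maps $\hat\omega:\mathcal O_*\to\mathcal O$ and $\Gamma:\Sc^d\times\mathcal O_*\to\mathbb B_1$ such that the graph of $\Gamma(\cdot,\omega)$ is an invariant Lagrangian torus of $\mathcal H_{\hat\omega(\omega)}$, on which the flow is conjugate to the linear flow of frequency $\omega$. The maps $\hat\omega-\mathrm{id}$ and $\Gamma$ are $\frac12$-Lipschitz in $\omega$.
\end{theo}

\subsection{A Version for Maps}
Let $\mathcal R_\omega(\varphi,y)=(\varphi+\omega,y)$.

\begin{cor}\label{cor:KAM}
Given $n\ge1$ and a bounded subset of $\R^n$, there are $l,c,C$ with the following property. Let $\omega$ range over a ball of radius $\varrho\le1$ in this subset. Let $\mathcal F_\omega:\Sc^n\times\mathbb B_2\to\Sc^n\times\R^n$ be a smooth family of exact symplectic maps with
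\[
\|\mathcal F_\omega-\mathcal R_\omega\|_{C^l}\le c\varrho,
\]
the norm including derivatives in $\omega$. Then, for $\omega$ in a compact set of positive measure, $\mathcal F_\omega$ has an invariant quasi-periodic torus. It is the graph of a continuous map $\Gamma(\cdot,\omega):\Sc^n\to\mathbb B_1$, and $\Gamma$ is $C/\varrho$-Lipschitz in $\omega$.
\end{cor}

\begin{proof}
The map $\mathcal R_\omega^{-1}\mathcal F_\omega$ is exact and close to the identity, so it has a small generating function. Multiply this function by a smooth function of $t$ which is $0$ near $t=0$ and $1$ near $t=1$, and compose the resulting isotopy with $\mathcal R_{t\omega}$. This exhibits $\mathcal F_\omega$ as the time-one map of a $1$-periodic Hamiltonian $\omega\cdot y+P(\varphi,y,t,\omega)$, with $\|P\|_{C^{l-2}}\le Cc\varrho$.

Let $y_{n+1}$ be conjugate to the angle $2\pi t$, and introduce a further parameter $s\in(1/2,2)$. The autonomous Hamiltonian $s(\omega\cdot y+2\pi y_{n+1}+P)$ has the frequency vector $s(\omega,2\pi)$, which covers a ball of radius $\varrho/C$ in $\R^{n+1}$. Divide the Hamiltonian and the frequencies by $\varrho/(CR_{n+1})$. For large $l$ and small $c$, Theorem \ref{thm:KAM} applies.

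Since $\hat\omega$ is bi-Lipschitz, we obtain invariant graphs for a compact set of $(\omega,s)$ of positive measure, with Lipschitz constant $C/\varrho$ in these parameters. By Fubini's theorem we may fix $s$. The sections of the graphs at $t=0$ are the required tori.
\end{proof}

\section{Invariant KAM Tori of the Gas}\label{sec:tori}

We choose $r_0$ so that Proposition \ref{prop:orbit} and Lemma \ref{lem:five} apply for $\rho<2r_0$. We take $\rho=2r$ in the set of full measure given by Proposition \ref{prop:orbit}(iii), and return to the sequence of particles fixed in Subsection \ref{sub:small}.

\begin{proof}[Proof of Theorem \ref{thm:tori}]
Apply Proposition \ref{prop:elliptic} with $H=2+\|h\|_{C^4}$. The resulting $\lambda$ and $u_*$ are moderate, so Proposition \ref{prop:return} gives the return map \eqref{eq:return}. All derivatives of $F_{\lambda,\beta}$ are moderate. Hence $\mathcal B$ is moderate, and so is $\mathcal B^{-1}$, because $|\det\mathcal B|\ge1$.

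Let $l$ be given by Corollary \ref{cor:KAM} for $n=3(N-1)$. Let $K$ be a large integer depending only on $l$, and put $\delta=\eps^{a/K}$. A positive power of $\delta$ times a moderate number tends to zero.

\emph{The translations.} The matrix $M$ is fixed and non-resonant, so we can put $F_{\lambda,\beta}$ into Birkhoff normal form at $u_*$ up to order $2K$. The change of variables is defined on a ball whose radius has a moderate inverse, and it and its inverse have moderate derivatives. In the new variables, $F_{\lambda,\beta}$ is $\exp\mathcal N(I)$ plus a remainder vanishing to order $2K$ at the origin. Here
\[
\mathcal N(I)=\omega^0\cdot I+\tfrac12I\cdot\mathcal BI+\cdots
\]
is a polynomial with moderate coefficients.

We use action-angle variables $(\varphi,I)$ on the region $|I-\delta\mathbf 1|\le\delta/2$. On this ball, $\nabla\mathcal N$ is a diffeomorphism whose inverse $I(\omega')$ has moderate derivatives. Its image contains the ball of radius $\delta^2$ about $\nabla\mathcal N(\delta\mathbf 1)$.

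\emph{The spins.} Fix $\varpi_*\in(1,2)^{N-1}$ with $\varpi_*/2\pi$ Diophantine. The function $\Theta$ has zero mean in $\theta$. So there is a function $\chi(\theta,\varpi)$, polynomial in $\varpi-\varpi_*$, such that
\[
\chi(\theta+\varpi,\varpi)-\chi(\theta,\varpi)-\Theta(\theta,\varpi)
\]
vanishes to order $K$ at $\varpi=\varpi_*$. Its coefficients are found successively from finitely many cohomological equations over the fixed rotation $\varpi_*$, so they have moderate derivatives.

\emph{Localization.} Let $\omega=(\omega',\omega'')$ range over the ball of radius $\varrho=\delta^2$ about $(\nabla\mathcal N(\delta\mathbf 1),\varpi_*)$. Define $y=(y',y'')\in\mathbb B_2$ by
\begin{equation}\label{eq:loc}
I=I(\omega')+\delta^4y',\qquad
\varpi=\omega''+\frac\eps J\bigl(\partial_\theta\chi(\theta,\omega'')+\delta^4y''\bigr).
\end{equation}
For fixed $\omega$, the symplectic form becomes $\eps\delta^4(dy'\wedge d\varphi+dy''\wedge d\theta)$. The return map becomes an exact symplectic map $\mathcal F_\omega$ in the variables $(\varphi,\theta,y)$.

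Up to moderate factors, $\mathcal F_\omega-\mathcal R_\omega$ consists of the following terms in the $C^l$ norm, where $C_l$ depends only on $l$:
\begin{itemize}
\item the variation of $\nabla\mathcal N$ with $y'$, of size $\delta^4$, and the difference $\varpi-\omega''$, of size $\eps$;
\item the Birkhoff remainder and the error in the equation for $\chi$, of size at most $\delta^{K-C_l}$;
\item the error terms of \eqref{eq:return}, of size at most $\eps^a\delta^{-C_l}=\delta^{K-C_l}$.
\end{itemize}
The loss $\delta^{-C_l}$ accounts for the differentiations, the polar coordinates and the division by $\delta^4$. With $K\ge C_l+4$ we get
\[
\|\mathcal F_\omega-\mathcal R_\omega\|_{C^l}=O(\delta^3)=o(\varrho).
\]
Corollary \ref{cor:KAM} gives invariant tori $y=\Gamma(\varphi,\theta,\omega)$ for $\omega$ in a compact set of positive measure, with Lipschitz constant $C\delta^{-2}$ in $\omega$.

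\emph{The measure.} Through \eqref{eq:loc}, all of these are invariant tori of the single map \eqref{eq:return}, and their union is compact. Fix the angles $(\varphi,\theta)$. The corresponding point of the torus with parameter $\omega$ satisfies
\[
(\nabla\mathcal N(I),\varpi)=\omega+\mathcal E(\omega),
\]
where the Lipschitz constant of $\mathcal E$ is at most $\delta^2+\eps$ times a moderate number. Thus $\omega\mapsto(I,\varpi)$ is bi-Lipschitz, and its image has positive measure. By Fubini's theorem, so does the union of the tori.

The orbits through these tori return to the domain of Proposition \ref{prop:return} indefinitely, in both directions of time. The bound on the energy in that proposition therefore holds along them at all times.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $p=r$, the spins are first integrals. Otherwise, the orbits through the tori of Theorem \ref{thm:tori} form an invariant set of positive Liouville measure. After shrinking $\mathcal U$, we may assume that on this set the rotation of one particle carries more than $3/4$ of the energy. Over every configuration there is a non-empty open set of velocities for which no particle does so. Hence the complement of the invariant set has positive measure in every connected component of the energy level.
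\end{proof}

The last argument also shows that ergodicity is not restored by identifying states which differ by a permutation of the particles.

The restriction to almost every $r$ was used only to approximate the phases in \eqref{eq:q}. The restriction to the plane is more substantial. In space, the axis of the rapidly spinning body brings in further slow degrees of freedom, which would also have to be stabilized.

\begin{question}
Is the dilute gas of nearly spherical triaxial hard ellipsoids on the three-torus non-ergodic as well?
\end{question}

\end{document}
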